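\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\GL}{GL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\begin{document}

\title[The proportion of cubic hypersurfaces with a rational point]{How quickly does the proportion of cubic hypersurfaces with a rational point converge?}
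\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 4$, Beneish and Keyes computed the limiting proportion of cubic hypersurfaces in $\P^n$ with a rational point. We determine the rate at which this limit is approached. Among cubic forms of Euclidean height at most $A$, the proportion differs from its limit by $O(A^{-2})$. We identify the term of order $A^{-2}$ and show that it is nonzero for $4\leq n\leq 8$, so the rate is optimal. The main step is to show that the Hasse principle fails for a proportion $O(A^{-2-\eta})$ of these forms, for some $\eta>0$. For cubic surfaces we obtain a small power saving.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\Z[x_0,\ldots,x_n]$ be a cubic form, with $n\geq3$, and let $X_f\subset\P^n$ be its zero locus. The height $\Ht(f)$ is the Euclidean norm of its $N=\binom{n+3}{3}$ coefficients. Writing $\cB(A)$ for the set of forms of height at most $A$, we study
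\[\rho_{3,n}(A)=\frac{\#\{f\in\cB(A):X_f(\Q)\neq\emptyset\}}{\#\cB(A)}.\]

Let $\rho_{3,n}(p)$ be the probability that a cubic form over $\Z_p$ has a nontrivial zero, and put $\rho_{3,n}=\prod_p\rho_{3,n}(p)>0$. Beneish and Keyes \cite{BK} expressed $\rho_{3,n}(p)$ as an explicit rational function of $p$, which is less than $1$ exactly when $n\leq 8$. Their main theorem says that, for $n\geq4$, the proportion $\rho_{3,n}(A)$ tends to the resulting explicit product.

Call $f$ \textit{exceptional} if $X_f$ is everywhere locally soluble but has no rational point. The global input to \cite{BK} is the work of Browning, Le Boudec, and Sawin \cite{BLS} on a conjecture of Poonen and Voloch \cite{PV}. It shows that for $n\geq4$ the exceptional forms have proportion $O((\log A)^{-1/(48n)})$. Browning and Zanoli \cite{BZ} recently settled $n=3$, with the bound $O((\log A)^{-1/144})$. When $n\geq8$ no nonsingular form is exceptional, by Heath-Brown \cite{HB} and Hooley \cite{Hooley}, and when $n\geq9$ every form has a rational zero, by Bonolis, Browning, Glas, and Wang \cite{BBGW}. For $3\leq n\leq7$, the logarithmic bounds are the best that we know of in the literature.

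In this paper we prove the theorem of Beneish and Keyes with the best possible error term.

\begin{theorem}\label{thm:main}
Let $n\geq4$. As $A\to\infty$ we have
\[\rho_{3,n}(A)=\rho_{3,n}+\frac{\Theta_n(\lfloor A^2\rfloor)+o(1)}{A^2},\]
where $\Theta_n$ is the bounded function given in \eqref{eq:Theta}. In particular $\rho_{3,n}(A)=\rho_{3,n}+O(A^{-2})$. For $4\leq n\leq8$ the error is not $o(A^{-2})$.
\end{theorem}

The term of order $A^{-2}$ is local in origin. Most of the work goes into showing that exceptional forms are too rare to affect it.

\begin{theorem}\label{thm:exc}
For each $n\geq4$ there is $\eta>0$ such that $\cB(A)$ contains $O(A^{N-2-\eta})$ exceptional forms.
\end{theorem}

\begin{remark}[forms of a single height]
There are $\gg m^{N/2-1}$ forms of height exactly $\sqrt m$. By Theorem \ref{thm:exc}, the proportion of these that satisfy the Hasse principle tends to $1$ as $m\to\infty$.
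\end{remark}

For surfaces we do not obtain the optimal rate, but we can replace the logarithm in \cite{BZ} by a power.

\begin{theorem}[Cubic surfaces]\label{thm:surf}
We have $\rho_{3,3}(A)=\rho_{3,3}+O(A^{-1/100})$.
\end{theorem}

Like \cite{BLS}, and the earlier work of Br\"udern and Dietmann \cite{BD} on diagonal forms, we estimate a variance over $f$. The idea of discarding points at which the vanishing linear forms have no short basis comes from \cite{BZ}, which builds on work of Zanoli. Our treatment of pairs of points is a dual form of \cite[Lemma 2.1]{BZ}, with quadratic forms in place of one of the two linear factors. Bounding local densities through the valuation of the gradient also goes back to \cite{BLS}. To get past the exponent $2$, we show that a small $p$-adic density forces $f$ to be close to a cone, and we take the variance within the corresponding residue classes. We control the singular series by its sixth and eighth moments, and use a signed weight to make the singular integral constant.

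Section \ref{sec:ELS} counts everywhere locally soluble forms and reduces Theorem \ref{thm:main} to Theorem \ref{thm:exc}. Sections \ref{sec:series}, \ref{sec:minor}, and \ref{sec:major} treat the singular series, the minor arcs, and the major arcs. We combine them in Section \ref{sec:count}.

\subsection*{Notation}
We put $s=n+1$ and $e(t)=e^{2\pi it}$, and $W_0$ is the product of the primes dividing $W$. We assume that $A$ is large and that $\eta>0$ is small in terms of $n$. Implied constants may depend on $n$, $\eta$, and an arbitrarily small $\epsilon>0$, except that those in an exponent $O(\eta)$ depend only on $n$.

\section{Everywhere local solubility}\label{sec:ELS}

\subsection{Forms close to a cone}

The valuation $v_p$ of a vector or polynomial is the least valuation of its entries or coefficients.

\begin{definition}
For a cubic form $f$ over $\Z_p$, let $\nu_p(f)$ be the least value of $v_p(\nabla f(x))$ at a primitive zero $x\in\Z_p^s$, or $\infty$ if there is no such zero. Put $j_p(f)=\lceil\nu_p(f)/2\rceil$. Let $\sigma_f(p^k)$ be $p^k$ times the proportion of $\P^n(\Z/p^k\Z)$ on which $f$ vanishes.

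For $j\geq1$, let $\cC_{p^j}$ be the set of $f$ which have no nonsingular zero modulo $p$ and which, after a change of variables in $\GL_s(\Z_p)$, do not involve $x_0$ modulo $p^j$. We write $f\in\cC_W$ if $f\in\cC_{p^j}$ for all $p^j\,\|\,W$.
\end{definition}

Over any field, a cubic form singular at $(1,0,\ldots,0)$ has the shape $x_0f_2(y)+f_3(y)$. If $f_2\neq0$, we get a nonsingular zero by choosing $y$ with $f_2(y)\neq0$ and solving for $x_0$. This has two consequences. First, by Chevalley's theorem, $j_p(f)>0$ if and only if $f\in\cC_p$. Second, if $X_f$ is not a cone, then $X_f(\Q_p)\neq\emptyset$ if and only if $j_p(f)<\infty$.

\begin{lemma}\label{lem:local}
Let $j\geq0$ be an integer.
\begin{enumerate}
\item Whether $j_p(f)\leq j$ depends only on $f$ modulo $p^{4j+1}$.
\item If $j_p(f)=j\geq1$, then $f\in\cC_{p^j}$, and $\sigma_f(p^k)\gg p^{-(n-3)j-1}$ for $k\geq3j$.
\item If $j_p(f)=0$, then $\sigma_f(p^k)\gg1$ for all $k$.
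\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Hensel's lemma. Now let $\nu=\nu_p(f)<\infty$ and $j=j_p(f)$. Moving a zero that attains $\nu$ to $(1,0,\ldots,0)$, we have
\[f=x_0^2f_1(y)+x_0f_2(y)+f_3(y),\qquad v_p(f_1)=\nu.\]
Put $\mu=v_p(f_2)$ and suppose that $2\mu<\nu$. Some basis vector, or sum of two distinct basis vectors, $y$ has $v_p(f_2(y))=\mu$. Then $f(t,uy)=uh(t,u)$, where
\[h=f_1(y)t^2+f_2(y)tu+f_3(y)u^2.\]
The discriminant of $h$ lies in $f_2(y)^2(1+4p\Z_p)$, so it is a square of valuation $2\mu$. Hence $h=c(u_1t-t_1u)(u_2t-t_2u)$ with $c\in\Z_p$ and $(t_i,u_i)$ primitive, and $v_p(\nabla h(t_i,u_i))=\mu$. Comparing middle coefficients, we may assume $v_p(u_1)\leq\mu$. The gradient of $f$ at the primitive zero $(t_1,u_1y)$ then has valuation at most $2\mu<\nu$, a contradiction. Thus $\mu\geq j$, and $f\in\cC_{p^j}$ if $j\geq1$.

It follows that $F(y)=p^{-j-\nu}f(1,p^jy)$ is integral, and that the origin is a nonsingular zero of its reduction. The geometric component through the origin is unique and reduced, hence defined over $\F_p$. By Lang--Weil \cite{LW}, the reduction has $\gg p^{n-1}$ nonsingular zeros; for bounded $p$ the origin suffices. Lifting these gives $\sigma_f(p^k)\gg p^kp^{-nj}p^{-(k-j-\nu)}$ for $k\geq j+\nu$. This proves (3), and also (2), because $2j-1\leq\nu\leq2j$.
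\end{proof}

Put $\kappa=\binom{n+2}{2}-n$ and $\kappa'=\binom{n+2}{3}-3n+2$. Both increase with $n$. We have $(\kappa,\kappa')=(7,3)$ for $n=3$ and $(11,10)$ for $n=4$.

\begin{lemma}\label{lem:rare}
The set $\cC_W$ occupies a proportion $O(W^{-\kappa+\epsilon}W_0^{-\kappa'})$ of the classes modulo $W$. For $1\leq T\leq A^{5/2}$, at most $O(A^{N+\epsilon}/T)$ forms in $\cB(A)$ lie in some $\cC_W$ with $W^\kappa W_0^{\kappa'-1}>T$.
\end{lemma}

\begin{proof}
Modulo $p^j$ there are $O(p^{nj})$ choices for the vertex of the cone, and each makes $\binom{n+2}{2}$ coefficients vanish. What remains is a cubic form in $n$ variables with no nonsingular zero modulo $p$. For large $p$, Lang--Weil shows that its reduction has no simple, absolutely irreducible factor over $\F_p$. The reduction is therefore a multiple of the norm of a linear form over $\F_{p^3}$, which leaves $O(p^{3n-2})$ possibilities. This proves the first claim.

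For the second, take $W$ minimal under divisibility. If all its prime factors are at most $A^{1/2}$, then $W\leq A^{1/2}T^{1/\kappa}\leq A$. Such $W$ contribute $\ll A^{N+\epsilon}T^{-1}\sum_{W\leq A}W_0^{-1}$, and the last sum is $O(A^\epsilon)$. Otherwise, modulo some $p>A^{1/2}$, the form lies in the scheme $Y$ of forms with linearly dependent partial derivatives. The generic fiber of $Y$ consists of cones and has codimension at least $\kappa$. By the geometric sieve \cite[Theorem 3.3]{Bhargava}, the number of $f\in\cB(A)$ lying in $Y$ modulo some $p>U$ is $O(A^NU^{1-\kappa}+A^{N-\kappa+1})$. For $U=A^{1/2}$ this is $O(A^{N-3})$.
\end{proof}

\subsection{The secondary term}

Let $\E$ denote the mean over $f\in\widehat\Z^N$, and let $\chi$ be the indicator function of the forms with a nontrivial zero over every $\Q_p$. For $r\in\Q/\Z$, the periodic function $e(r\Ht(f)^2)$ extends to $\widehat\Z^N$. Define
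\begin{equation}\label{eq:Theta}
\gamma(r)=\E\big[(\chi(f)-\rho_{3,n})e(r\Ht(f)^2)\big],\qquad
\Theta_n(M)=\frac N2\sum_{0\neq r\in\Q/\Z}\frac{\gamma(r)e(-rM)}{1-e(r)}.
\end{equation}

\begin{proposition}\label{prop:ELS}
For $n\geq4$ the series \eqref{eq:Theta} converges absolutely, and the proportion of everywhere locally soluble forms in $\cB(A)$ is $\rho_{3,n}+(\Theta_n(\lfloor A^2\rfloor)+o(1))A^{-2}$. For $n=3$ it is $\rho_{3,3}+O(A^{-1})$.
\end{proposition}

\begin{proof}
Real solubility is automatic. Put $g_p=\mathbf 1_{j_p\leq1}-1$, put $g_{p^j}=\mathbf 1_{j_p=j}$ for $j\geq2$, and extend multiplicatively. By Lemma \ref{lem:local}, $g_W$ has period $W^4W_0$ and $|g_W|\leq\mathbf 1_{\cC_W}$. Since $1+\sum_{j\geq1}g_{p^j}=\mathbf 1_{j_p<\infty}$, we have $\chi=\sum_Wg_W$ in $L^1(\widehat\Z^N)$.

There are $O(A^{N-\kappa})$ cones in $\cB(A)$. For any other $f\in\cB(A)$, the matrix of coefficients of its partial derivatives has a nonzero maximal minor, and every $W$ with $f\in\cC_W$ divides it. So $\chi(f)=\sum_Wg_W(f)$, with $O(A^\epsilon)$ nonzero terms. Put $h_W=g_W-\E g_W$. Lemma \ref{lem:rare} gives
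\begin{equation}\label{eq:trunc}
\sum_{f\in\cB(A)}(\chi(f)-\rho_{3,n})=\sum_{W\leq A^{1/5}}\ \sum_{f\in\cB(A)}h_W(f)+O\big(A^{N-\min(\kappa,11)/5+\epsilon}\big).
\end{equation}

By Bentkus and G\"otze \cite{BG}, when $N\geq9$ the number of integer points in a ball of radius $U\geq1$ differs from its volume by $O(U^{N-2})$, uniformly in the center. If $h$ has mean zero and period $q\leq A$, it follows that
\begin{equation}\label{eq:BG}
\sum_{f\in\cB(A)}h(f)\ll A^{N-2}q^2\,\E|h|.
\end{equation}
For $h=h_W$ this is $O(A^{N-2}W^{8-\kappa+\epsilon})$. That settles $n=3$, and gives the error $O(A^{-2})$ for $n\geq4$.

Let $n\geq4$, and define $\gamma_h$ and $\Theta_h$ by \eqref{eq:Theta} with $h$ in place of $\chi-\rho_{3,n}$. If $r$ has denominator $d$, the usual bound for Gauss sums on each class modulo $q$ gives $|\gamma_h(r)|\leq(\gcd(d,2q^2)/d)^{N/2}\,\E|h|$. The sum of $|1-e(r)|^{-1}$ over these $r$ is $O(d^{1+\epsilon})$. Hence
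\begin{equation}\label{eq:abs}
\sum_{r\neq0}\frac{|\gamma_h(r)|}{|1-e(r)|}\ll q^{2+\epsilon}\,\E|h|.
\end{equation}
Summing over $h=h_W$ shows that $\Theta_n=\sum_W\Theta_{h_W}$ converges absolutely.

For fixed $h$, the classical asymptotic formula for sums of squares with congruence conditions (see \cite{Malyshev}) reads
\[\sum_{\Ht(f)^2=m}h(f)=\frac N2V_Nm^{N/2-1}\sum_{r\in\Q/\Z}\gamma_h(r)e(-rm)+O_h(m^{N/4}),\]
where $V_N$ is the volume of the unit ball. Here $\gamma_h(0)=0$. For $r\neq0$, partial summation gives
\[\sum_{m\leq M}m^{N/2-1}e(-rm)=\frac{M^{N/2-1}e(-rM)}{1-e(r)}+O(d^2M^{N/2-2}).\]
Thus the mean of $h$ over $\cB(A)$ is $(\Theta_h(\lfloor A^2\rfloor)+o(1))A^{-2}$. We apply this in \eqref{eq:trunc} for $W\leq T$, with $T$ fixed. By \eqref{eq:BG} and \eqref{eq:abs}, the remaining $W$ change the coefficient of $A^{-2}$ by $O(1/T)$. Now let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Theorem \ref{thm:exc}]
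The asymptotic formula follows from Proposition \ref{prop:ELS}. The mean value of $(-1)^M\Theta_n(M)$ over the positive integers is $N\gamma(1/2)/4$, so it remains to show that $\gamma(1/2)\neq0$ for $n\leq8$.

Let $\Omega$ be the set of forms over $\Z_2$ with no nontrivial zero. It has positive measure. Since $\Ht(f)^2\equiv f(1,\ldots,1)\pmod2$, we have
\[\gamma(1/2)=-\prod_{p>2}\rho_{3,n}(p)\cdot\int_\Omega(-1)^{f(1,\ldots,1)}\,df.\]
A fraction $2^{-N}$ of $\Omega$ is divisible by $2$. By \cite[Proposition 4.1]{BK}, every other member of $\Omega$ reduces to the norm of a nonzero linear form over $\F_8$. It therefore vanishes on at most $2^n-1$ of the $2^{n+1}-1$ nonzero vectors of $\F_2^s$. As $\Omega$ is invariant under $\GL_s(\Z_2)$, the mean of $(-1)^{f(1,\ldots,1)}$ on $\Omega$ is at most
\[2^{-N}-\frac{1-2^{-N}}{2^{n+1}-1}<0.\qedhere\]
\end{proof}

\section{The singular series}\label{sec:series}

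With $c_q$ denoting the Ramanujan sum, put
\[a_f(q)=\frac1{\#\P^n(\Z/q\Z)}\sum_{x\in\P^n(\Z/q\Z)}c_q(f(x)),\qquad\fS_f(Q)=\sum_{q\leq Q}a_f(q).\]
Then $a_f$ is multiplicative and $\sum_{i\leq k}a_f(p^i)=\sigma_f(p^k)$.

Let $f\in\cB(A)$ be nonsingular. The resultant $D_f$ of its partial derivatives is a nonzero integer of size $A^{O(1)}$. For $p\nmid D_f$ we have $j_p(f)=0$, and Deligne's estimate \cite{Deligne} and Hensel's lemma give
\begin{equation}\label{eq:Deligne}
a_f(p)\ll p^{-(n-1)/2},\qquad a_f(p^k)=0\quad(k\geq2).
\end{equation}
If $f$ is also everywhere locally soluble, put $W=W(f)=\prod_pp^{j_p(f)}$, so that $f\in\cC_W$. Lemma \ref{lem:local} and \eqref{eq:Deligne} show that
\begin{equation}\label{eq:product}
\prod_p\sigma_f(p^{k_p})\gg\frac{A^{-\epsilon}}S,\qquad S=W^{n-3}W_0,
\end{equation}
where the product is over any set of primes up to $A^2$, and $k_p\geq3j_p(f)$. To pass from this product to $\fS_f(Q)$ we need to bound $a_f(q)$ when $q$ is not coprime to $D_f$.

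\begin{lemma}\label{lem:moment}
Let $0\leq u\leq n$ be an integer and $m=2u+2$. Then $\E\,a_f(q)^m\ll q^{m-1-(u+1)n+u(u-1)/2+\epsilon}$.
\end{lemma}

\begin{proof}
It suffices to treat $q=p^k$, with $O((k+1)^u)$ in place of $q^\epsilon$. Partition $\P^n(\Z/q\Z)$ into $s$ subsets of the standard affine charts. By Minkowski's inequality we may treat each separately. By orthogonality, the moment is at most $q^{-nm}$ times the number of units $b_1,\ldots,b_m$ and vectors $y_1,\ldots,y_m\in(\Z/q\Z)^n$ such that $\sum_ib_ih(y_i)=0$ for every polynomial $h$ of degree at most $3$. We keep only the conditions of degree at most $2$.

The constant polynomial leaves at most $q^{m-1}$ choices for the $b_i$. Fix one, and put $G(h)=q^{-n}\sum_ye(h(y)/q)$. The proportion of admissible $(y_i)$ is the mean of $\prod_iG(b_i(g+l))$ over quadratic forms $g$ and linear forms $l$. Let $B$ be the Hessian matrix of $g$, and let $\pi(B)$ be the proportion of vectors $z$ with $Bz=0$. Differencing gives $|G(b_i(g+l))|^2\leq\pi(B)$, while the mean of $|G(b_i(g+l))|^2$ over $l$ is $q^{-n}$. So the proportion is at most $q^{-n}$ times the mean of $\pi(B)^u$.

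At the cost of a factor $2^n$ when $p=2$, we may take $B$ to be uniform among symmetric matrices. We want the probability that $Bz_1=\cdots=Bz_u=0$ for random $z_i$. Fix $z_1,\ldots,z_i$ and condition on $B$ killing them. They lie in a free direct summand $U$ of rank $i$, and the law of $B$ is unchanged on adding a random symmetric form $B'$ on $(\Z/q\Z)^n/U$. For $0\leq d\leq k$, the image of $z_{i+1}$ in this quotient is $p^d$ times a primitive vector with probability at most $p^{-d(n-i)}$. In that case $B'z_{i+1}$ is uniform on a set of size $p^{(k-d)(n-i)}$. So $Bz_{i+1}=0$ with conditional probability at most $(k+1)q^{-(n-i)}$. Multiplying over $0\leq i<u$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:tail}
Let $n\geq4$, and let $R$ be the least common multiple of the positive integers up to $A^{1+\eta}$. All but $O(A^{N-2-\eta})$ of the nonsingular $f\in\cB(A)$ satisfy, for every $1\leq Q\leq A^{1+\eta}$,
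\[\sum_{q\mid R,\ q>Q}|a_f(q)|\ll A^{O(\eta)}\cdot\begin{cases}A^{1/4}Q^{-1/2}+A^{-3/14}&n=4,\\A^{1/3}Q^{-1}&n\geq5.\end{cases}\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:moment} gives $\E\,a_f(q)^m\ll q^{-t+\epsilon}$ for $(m,t)=(6,6),(8,6)$ when $n=4$, and for $(m,t)=(6,9)$ when $n\geq5$. The mean over $\cB(A)$ is larger by a factor $O((1+q/A)^N)$ at most. By Markov's inequality, after discarding $O(A^{N-2-\eta})$ forms we have
\begin{equation}\label{eq:Markov}
a_f(q)^m\leq A^{2+2\eta}q^{1-t}(1+q/A)^N\qquad\text{for all }q\leq A^2.
\end{equation}
If $q\mid R$ and $q>A^{1+\eta}$, write $q$ as a product of $k\geq2$ pairwise coprime factors not exceeding $A^{1+\eta}$, with $k$ minimal. Any two factors have product greater than $A$, so $q\geq A^{k/2}$. Applying \eqref{eq:Markov} with $m=6$ to each factor gives
\begin{equation}\label{eq:blocks}
|a_f(q)|\leq A^{k(1/3+O(\eta))}q^{(1-t)/6}.
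\end{equation}

Let $n=4$, so that $N=35$. For $q\leq A$ we use \eqref{eq:Markov} with $m=8$. For $A<q\leq A^{37/35}$ it gives $|a_f(q)|\leq A^{-3/14+O(\eta)}$ with $m=6$. For larger $q$, \eqref{eq:blocks} gives the same bound if $k=2$. If $k\geq3$, it gives $q^{-1/6+O(\eta)}$, with $q\geq A^{3/2}$. For $n\geq5$, the right side of \eqref{eq:blocks} is at most $q^{-2/3+O(\eta)}$. Thus for every $q\mid R$,
\begin{equation}\label{eq:pointwise}
|a_f(q)|\ll A^{O(\eta)}q^{-\eta}\cdot\begin{cases}A^{1/4}q^{-1/2}+A^{-3/14}&n=4,\\A^{1/3}q^{-1}+A^{-2/3}&n\geq5.\end{cases}
\end{equation}

Finally write $q=q_1q_2$, where $q_1$ is coprime to $D_f$ and every prime factor of $q_2$ divides $D_f$. By \eqref{eq:Deligne}, the sum of $|a_f(q_1)|$ over $q_1>Q/q_2$ is $\ll A^\eta\min(1,q_2/Q)^{(n-3)/2}$. We apply \eqref{eq:pointwise} to $q_2$ and use $\sum_{q_2}q_2^{-\eta}\ll A^\eta$.
\end{proof}

\section{The minor arcs}\label{sec:minor}

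\subsection{Good points}

For primitive $x\in\Z^s$, let $x^\perp$ be the lattice of integer vectors orthogonal to $x$. Its successive minima $\lambda_1(x)\leq\cdots\leq\lambda_n(x)$ have product $\asymp|x|$.

\begin{definition}
Let $H\geq1$. A primitive $x$ is \textbf{$H$-good} if every symmetric integer matrix within $\lambda_n(x)/H$ of the line $\R xx^T$, in operator norm, lies on that line.
\end{definition}

\begin{lemma}\label{lem:bad}
The number of primitive $x$ with $|x|\asymp P$ that are not $H$-good is $O(P^{s+\epsilon}\delta(P,H))$, where
\[\delta(P,H)=\begin{cases}P^{1/5}H^{-8/5}+P^{4/3}H^{-10/3}+P^3H^{-6}&n=4,\\PH^{-n/2}&n\neq4.\end{cases}\]
\end{lemma}

\begin{proof}
We may fix powers of two $\Lambda_i$ with $\Lambda_i\leq\lambda_i(x)<2\Lambda_i$. Choose independent $L_i\in x^\perp$ with $|L_i|=\lambda_i(x)$. If the matrix $C$ shows that $x$ is not good, then some $CL_i$ is nonzero. Take the least such $i$ and put $u=CL_i$. By the symmetry of $C$,
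\begin{equation}\label{eq:u}
1\leq|u|\ll\Lambda_i\Lambda_n/H,\qquad L_k\cdot u=0\quad(k<i).
\end{equation}

There are $O(P^s)$ independent tuples $(L_j')$ with $|L_j'|\ll\Lambda_j$, and each is orthogonal to just two primitive vectors. Each $x$ arises from at least $\prod_{k<j}\Lambda_j/\Lambda_k$ tuples, namely $L_j'=L_j+\sum_{k<j}t_{jk}L_k$ with integers $0\leq t_{jk}\leq\Lambda_j/\Lambda_k$. So the number of $x$ is $O(P^s\tau)$, where
\[\tau=\prod_{k<j}\Lambda_k/\Lambda_j\ll P\Lambda_n^{-n}.\]
Since $\Lambda_n^2\gg H$ by \eqref{eq:u}, this settles $n\neq4$. For $n=4$ we have $\tau=\Lambda_1^3\Lambda_2\Lambda_3^{-1}\Lambda_4^{-3}$, and there are three cases.

If $i\leq2$, then $\Lambda_2\Lambda_4\gg H$, and $\tau\leq(\Lambda_1\Lambda_3/(\Lambda_2\Lambda_4))^3\ll P^3H^{-6}$.

If $i=3$, put $D=\Lambda_3\Lambda_4$, so that $\tau\leq(\Lambda_1\Lambda_2/D)^2\ll P^2D^{-4}$. There are $O((D/H)^5)$ choices of $u$. For each, the conditions $L_1'\cdot u=L_2'\cdot u=0$ save a factor $\Lambda_1\Lambda_2\asymp P/D$ in the count of tuples. So the number of $x$ is
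\[\ll P^5\min(P^2D^{-4},\,PD^2H^{-5})\leq P^5\cdot P^{4/3}H^{-10/3}.\]

If $i=4$, then $x$ and $u$ lie in the primitive rank two lattice $\Gamma$ orthogonal to $L_1,L_2,L_3$, and $\det\Gamma\ll P/\Lambda_4$. Let $u_0$ be a shortest nonzero vector of $\Gamma$ and suppose $\det\Gamma\asymp\Delta$. Then $\Gamma$ is determined by $u_0$ and a vector of length $\asymp\Delta/|u_0|\gg1$ in the projection of $\Z^5$ orthogonal to $u_0$. This projection has determinant $1/|u_0|$ and is generated by vectors of length at most $1$. The number of $\Gamma$ is therefore
\[\ll\sum_{0<|u_0|\ll\Lambda_4^2/H}\Delta^4|u_0|^{-3}\ll\Delta^4\Lambda_4^4H^{-2}.\]
Each contains $O(1+P^2/\Delta)=O(P^2/\Delta)$ primitive vectors of length $O(P)$. Summing over dyadic $\Delta\ll P/\Lambda_4$, and also using the bound for $\tau$, the number of $x$ is
\[\ll P^5\min(\Lambda_4H^{-2},\,P\Lambda_4^{-4})\leq P^5\cdot P^{1/5}H^{-8/5}.\qedhere\]
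\end{proof}

\subsection{The variance in a residue class}

\begin{proposition}\label{prop:var}
Let $1\leq W\leq A^{1/2}$ be an integer, $H=A/(2s^2W)$, and $P,Q\geq1$. Let $\cG$ be a set of $H$-good vectors with $|x|\asymp P$, and let $\omega\ll1$ be a function on $\R^s$. Let $\fm\colon\R/\Z\to[0,1]$ be a measurable function which vanishes at $\alpha$ whenever $|q\alpha-a|\leq Q/(AP^3)$ for some integers $a$ and $1\leq q\leq Q$. Put
\[E_\omega(f)=\int_0^1\fm(\alpha)\sum_{x\in\cG}\omega(x/P)e(\alpha f(x))\,d\alpha.\]
Then for every integral form $f_0$,
\[\sum_{\substack{f\in\cB(A)\\f\equiv f_0\bmod W}}\left|\frac{A}{P^{n-2}}E_\omega(f)\right|^2\ll\left(\frac AW\right)^N\left(\frac{W^n}{Q^{n-2}}+\frac{WA}{P^{n-2}}\right).\]
\end{proposition}

\begin{proof}
Insert the weight $\Phi(f/A)$, where $\Phi\geq0$ is a Schwartz function, $\Phi\geq1$ on the unit ball, and $\widehat\Phi$ is supported in the unit ball. Expand the square and apply Poisson summation in $f$. This gives
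\begin{equation}\label{eq:Poisson}
\sum_f|E_\omega(f)|^2\ll(A/W)^N\sum_{x,y\in\cG}J(x,y).
\end{equation}
Here $J(x,y)$ is the measure of the set of $(\alpha,\beta)\in(\R/\Z)^2$ with $\fm(\alpha)\fm(\beta)\neq0$ for which some symmetric integer array $(T_{ijk})$ satisfies
\[|T_{ijk}-W\alpha x_ix_jx_k+W\beta y_iy_jy_k|\leq W/A\qquad\text{for all }i,j,k.\]
For $L\in\Z^s$, let $T_L$ be the symmetric matrix $(\sum_kT_{ijk}L_k)$. Note that $T_LL'=T_{L'}L$.

First consider a single good vector $y$, and suppose that $|T_{ijk}-W\beta y_iy_jy_k|\leq2W/A$ for all $i,j,k$. For a standard basis vector $L$, the matrix $T_L$ is within $1/H$ of $\R yy^T$, so it is a multiple of $yy^T$. By symmetry and primitivity, $T_{ijk}=ay_iy_jy_k$ with $a\in\Z$. Hence $|W\beta-a|\ll1/(HP^3)$, and such $\beta$ have measure $O(1/(HP^3))$. Taking differences, we see that for fixed $x,y,\alpha$ the $\beta$ counted by $J(x,y)$ have measure $O(1/(HP^3))$. In particular, the pairs $x=\pm y$ contribute $O(P^{n-2}/H)$ to the sum of $J(x,y)$.

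Now let $x\neq\pm y$. By symmetry we may assume $\lambda_n(y)\leq\lambda_n(x)$. Let $\Delta$ be the determinant of the primitive rank two lattice containing $x$ and $y$, and let $g$ be the index of $\Z x+\Z y$ in it. Then $|x\wedge y|=g\Delta$ and $\{L\cdot x:L\in y^\perp\}=g\Z$. For $L\in y^\perp$ we have
\[\|T_L-W\alpha(L\cdot x)xx^T\|\leq|L|/H.\]
As $x$ is good, $T_L$ is a multiple of $xx^T$ for $n$ independent $L\in y^\perp$, and so for all $L\in y^\perp$. Write $T_L=k(L)xx^T$, where $k(L)\in\Z$. The relation $k(L)(L'\cdot x)=k(L')(L\cdot x)$ shows that $k(L)=a(L\cdot x)/g$ for some $a\in\Z$. Therefore
\[|W\alpha-a/g|\,|L\cdot x|\,|x|^2\leq|L|/H.\]
By homogeneity and continuity this holds for every real $L$ orthogonal to $y$. Take $L$ to be the projection of $x$, for which $|L\cdot x|/|L|=g\Delta/|y|$. With $G=P^2/\Delta$, we obtain
\[g\ll G,\qquad|gW\alpha-a|\ll\frac G{HP^3}\ll\frac{GW}{AP^3}.\]
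Thus $J(x,y)\ll G/(HP^3)^2$, and the hypothesis on $\fm$ gives $J(x,y)=0$ unless $GW\gg Q$.

There are $O(\Delta^s)$ primitive rank two lattices in $\Z^s$ of determinant $\asymp\Delta$, by Schmidt \cite{Schmidt}. Each contains $O((P^2/\Delta)^2)$ independent pairs of length $O(P)$. Summing over dyadic $\Delta\ll P^2W/Q$, the pairs $x\neq\pm y$ contribute
\[\ll(HP^3)^{-2}\sum_\Delta\Delta^s(P^2/\Delta)^3\ll H^{-2}(P^2W/Q)^{n-2}.\]
The proposition now follows from \eqref{eq:Poisson}.
\end{proof}

\section{The major arcs}\label{sec:major}

Fix an even smooth function $\psi\colon\R\to[0,1]$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $Q\geq1$ and $QA^{2\eta}\leq P\leq A^2$. Put $Q_1=QA^\eta$ and
\[\fm(\alpha)=1-\sum_{q\leq Q}\ \sum_{\substack{a\in\Z\\\gcd(a,q)=1}}\psi\left(\frac{(q\alpha-a)AP^3}{Q_1}\right).\]
The summands have disjoint supports, so $\fm$ satisfies the hypothesis of Proposition \ref{prop:var}.

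\begin{proposition}\label{prop:major}
There are a constant $c>0$ and a finite set of bounded functions $\omega$, depending only on $n$, with the following property. Let $\cG$ be the set of $H$-good vectors with $cP\leq|x|\leq3P$. If $A/2<\Ht(f)\leq A$ and $X_f(\Q)=\emptyset$, then
\begin{equation}\label{eq:key}
|\fS_f(Q)|\ll\frac A{P^{n-2}}\sum_\omega|E_\omega(f)|+A^{O(\eta)}\bigg(Q\delta(P,H)+\frac{Q^n}{P^n}\Big(Q+\sum_{q\leq Q}|a_f(q)|\Big)\bigg).
\end{equation}
\end{proposition}

\begin{proof}
Put $F=f/A$. Fix a finite set of unit vectors, stable under negation, on which no nonzero cubic form vanishes identically. One of them, $u$, has $F(u)\gg1$. Write $x=tu+z$ with $z\perp u$. If $c$ is small enough, then $F(x)$ has the sign of $t$, and $|F(x)|\gg1$, whenever $1\leq|t|\leq2$ and $|z|\leq2c$. For each $u$, fix a smooth $\phi(z)$ of integral $1$ supported in $c\leq|z|\leq2c$. We use the signed weight
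\[w(x)=\frac{\partial F}{\partial t}(x)\,\psi(t)\phi(z).\]
It is a linear combination, with bounded coefficients, of the functions $x_ix_j\psi(t)\phi(z)$. As $u,i,j$ vary, these are our functions $\omega$.

Let $\Psi(v)=\int_{-\infty}^v\widehat\psi$. It tends rapidly to $0$ at $-\infty$ and to $1$ at $+\infty$. For $Y\geq1$ put $h_Y=w\cdot Y\widehat\psi(YF)$. Integrating by parts in $t$ gives, for every $k$,
\begin{equation}\label{eq:integral}
\int h_Y(x)\,dx=-\int\psi'(t)\phi(z)\Psi(YF(x))\,dx=1+O_k(Y^{-k}).
\end{equation}

For $m\in\Z$ put
\[K(m)=\int_0^1(1-\fm(\alpha))e(\alpha m)\,d\alpha=\frac1{AP^3}\sum_{q\leq Q}c_q(m)\frac{Q_1}q\,\widehat\psi\left(\frac{mQ_1}{qAP^3}\right).\]
Since $f$ has no nontrivial zero, the sum of $w(x/P)K(f(x))$ over $\cG$ equals $-E_w(f)$, which is $O(\sum_\omega|E_\omega(f)|)$. Moreover $|c_q(m)|\leq\gcd(q,m)$, so for $0<|x|\leq3P$,
\begin{equation}\label{eq:divisor}
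\sum_{q\leq Q}|c_q(f(x))|\,Q_1/q\ll A^\epsilon Q_1.
\end{equation}
By Lemma \ref{lem:bad}, we may extend the sum from $\cG$ to all primitive $x$ at a cost of $O(A^\epsilon Q_1\delta(P,H)P^{n-2}/A)$. The extended sum is
\begin{equation}\label{eq:extended}
\frac1{AP^3}\sum_{q\leq Q}\ \sum_{x\text{ primitive}}c_q(f(x))\,h_{Q_1/q}(x/P).
\end{equation}

For each $q$, we sum over the $x$ that are primitive modulo $q$, and remove the other common factors by summing $\mu(d)$ over $d\mid x$ with $\gcd(d,q)=1$. Put $D=P/(Q_1A^\eta)\geq1$. By \eqref{eq:divisor}, the terms with $d>D$ contribute $O(A^\epsilon Q_1D^{-n}P^{n-2}/A)$.

For $d\leq D$, apply Poisson summation to $x/d$ in each class modulo $q$. With $Y=Q_1/q\geq A^\eta$, the derivatives of $h_Y$ of order $k$ are $O_k(Y^{k+1})$, and the nonzero frequencies have length at least $P/(dq)\geq YA^\eta$. They therefore contribute less than any fixed negative power of $A$, as does the error in \eqref{eq:integral}. The main term is
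\[\frac{P^{n-2}}A\sum_{q\leq Q}a_f(q)\prod_{p\mid q}(1-p^{-s})\sum_{\substack{d\leq D\\\gcd(d,q)=1}}\frac{\mu(d)}{d^s}
=\frac{P^{n-2}}A\bigg(\frac{\fS_f(Q)}{\zeta(s)}+O\Big(D^{-n}\sum_{q\leq Q}|a_f(q)|\Big)\bigg).\]
Comparing the two estimates for \eqref{eq:extended} gives \eqref{eq:key}.
\end{proof}

\section{Counting the exceptional forms}\label{sec:count}

We first dispose of singular forms. If $X_f$ has exactly one geometric singular point, that point is rational. If it has exactly two, the line joining them is rational and lies on $X_f$. Three noncollinear singular points impose $3n+3$ conditions on $f$ and move in $3n$ dimensions. Three collinear ones make $X_f$ singular along a line, which imposes $3n+1$ conditions, and lines move in $2n-2$ dimensions. So the singular exceptional forms lie in a variety of codimension at least $3$, and $\cB(A)$ contains $O(A^{N-3})$ of them.

By dyadic summation, it remains to count the nonsingular exceptional $f$ with $A/2<\Ht(f)\leq A$. We write $W=W(f)$ and $S=W^{n-3}W_0$, as in \eqref{eq:product}.

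\begin{proof}[Proof of Theorem \ref{thm:exc}]
Discarding $O(A^{N-2-\eta})$ forms, we may assume that the conclusion of Proposition \ref{prop:tail} holds and, by Lemma \ref{lem:rare}, that
\begin{equation}\label{eq:range}
W^\kappa W_0^9\leq A^{2+2\eta}.
\end{equation}
Then $W^3\leq A$, so \eqref{eq:product} gives $\sum_{q\mid R}a_f(q)\gg A^{-\epsilon}/S$. Proposition \ref{prop:tail} with $Q=1$ also gives $\sum_{q\mid R}|a_f(q)|\ll A^{1/2}$.

We will choose $P$, $H$, and $A^{1/2}\leq Q\leq A^{1+\eta}$ so that
\begin{equation}\label{eq:errors}
S\bigg(\sum_{q\mid R,\ q>Q}|a_f(q)|+Q\delta(P,H)+\frac{Q^{n+1}}{P^n}\bigg)\ll A^{-1/132+O(\eta)}.
\end{equation}
For small $\eta$ this implies $\fS_f(Q)\gg A^{-\epsilon}/S$, and then \eqref{eq:key} forces
\begin{equation}\label{eq:large}
\frac A{P^{n-2}}\sum_\omega|E_\omega(f)|\gg\frac{A^{-\epsilon}}S.
\end{equation}

\textit{The case $n\geq5$.} Take $P=A^{6/5}$, $Q=A^{9/10}$, and $H=A/(2s^2)$. Since $7(n-3)\leq\kappa$, \eqref{eq:range} gives $S\leq A^{2/7+\eta}$. Up to a factor $A^{O(\eta)}$, the three terms in parentheses in \eqref{eq:errors} are at most $A^{-17/30}$, $A^{-2/5}$, and $A^{-3/5}$, so \eqref{eq:errors} holds. By Proposition \ref{prop:var} with modulus $1$, the number of $f$ satisfying \eqref{eq:large} is
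\[\ll A^{N+4/7+O(\eta)}(A^{-27/10}+A^{-13/5})\ll A^{N-2-1/35+O(\eta)}.\]

\textit{The case $n=4$.} We count separately for each value of $W$, taking
\[P=A^{3/2+\eta}W^{-5/3},\qquad Q=A^{1+\eta}W^{-2/3},\qquad H=A/(2s^2W).\]
Here $S=WW_0$. Up to a factor $A^{O(\eta)}$, the left side of \eqref{eq:errors} is bounded by the sum of the six terms in Table \ref{tab:errors}. Since $W_0\leq W$, \eqref{eq:range} gives $WW_0\leq A^{1/5+\eta}$. It also gives $W^bW_0\leq A^{b(2+2\eta)/11}$ for $b\geq11/9$. These inequalities yield the last column, and \eqref{eq:errors} follows.

\begin{table}[h]
\centering
\caption{The error terms for $n=4$, up to a factor $A^{O(\eta)}$}
\label{tab:errors}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l l l}
\hline Term & Size & Bound\\ \hline
$SA^{1/4}Q^{-1/2}$ & $A^{-1/4}W^{4/3}W_0$ & $A^{-1/132}$\\
$SA^{-3/14}$ & $A^{-3/14}WW_0$ & $A^{-1/70}$\\
$SQP^{1/5}H^{-8/5}$ & $A^{-3/10}W^{8/5}W_0$ & $A^{-1/110}$\\
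$SQP^{4/3}H^{-10/3}$ & $A^{-1/3}W^{13/9}W_0$ & $A^{-7/99}$\\
$SQP^3H^{-6}$ & $A^{-1/2}W^{4/3}W_0$ & $A^{-17/66}$\\
$SQ^5P^{-4}$ & $A^{-1}W^{13/3}W_0$ & $A^{-7/33}$\\ \hline
\end{tabular}
\end{table}

The forms with $W(f)=W$ lie in $\cC_W$, which consists of $O(W^{N-11+\epsilon}W_0^{-10})$ classes modulo $W$. We apply Proposition \ref{prop:var} to each class. By \eqref{eq:large}, the number of these forms is
\[\ll A^{N+\epsilon}W^{-11}W_0^{-10}S^2\left(\frac{W^4}{Q^2}+\frac{WA}{P^2}\right)\ll A^{N-2-2\eta+\epsilon}W^{-11/3}.\]
Summing over $W$ completes the proof of Theorem \ref{thm:exc}, and with it that of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surf}]
Let $n=3$. By Proposition \ref{prop:ELS}, it suffices to show that the exceptional forms have proportion $O(A^{-1/80+\epsilon})$. Take $P=A^{11/10}$, $Q=A^{1/10}$, $H=A/(2s^2)$, and $y=A^{1/40}$. By Lemma \ref{lem:rare} we may assume $W^7W_0^2\leq A^{1/80}$, so that $S=W_0\leq A^{1/720}$ and $W^3\leq y$. Let $R=\prod_pp^{k_p}$ now be the least common multiple of the positive integers up to $y$. By \eqref{eq:product},
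\[\Pi=\sum_{q\mid R}a_f(q)\gg A^{-\epsilon}/S.\]

As a function of $f$, $a_f(q)$ is a combination of additive characters of exact order $q$. Hence $\E[a_f(q)a_f(q')]=0$ for $q\neq q'$, while $\E\,a_f(q)^2\ll q^{-2+\epsilon}$ by Lemma \ref{lem:moment}. Averaging over $\cB(A)$ instead changes these means by $O((qq')^2/A)$. So for $Y\leq Q$, the sum of $a_f(q)$ over any fixed subset of $(Y,Qy]$ has mean square
\begin{equation}\label{eq:ms}
\ll Y^{-1+\epsilon}+(Qy)^6/A\ll Y^{-1+\epsilon}.
\end{equation}

Given $q\mid R$ with $q>Q$, multiply its prime power factors together, in decreasing order of the primes, until the product first exceeds $Q$. This product lies in $(Q,Qy]$. Grouping terms by the last prime $p$ used, we find that
\[\fS_f(Q)=\Pi+T_0-\sum_{p\leq y}T_p\prod_{\ell<p}\sigma_f(\ell^{k_\ell}),\]
where $\ell$ runs over primes. Here $T_0$ is the sum of $a_f(q)$ over the $q\leq Q$ that do not divide $R$, all of which exceed $y$, and each $T_p$ is the sum of $a_f(q)$ over a fixed subset of $(Q,Qy]$.

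By \eqref{eq:ms}, outside a proportion $O(y^{-1/2+\epsilon})$ of forms we have $|T_0|\leq y^{-1/4}$ and $|T_p|\leq y^{-5/4}$ for all $p$. Applying \eqref{eq:product} to the primes in $[p,y]$ shows that each product over $\ell$ is $O(A^\epsilon S\Pi)$. Hence $\fS_f(Q)=(1+o(1))\Pi$. Since $|a_f(q)|\leq q$, the second term in \eqref{eq:key} is $O(A^{-3/10+O(\eta)})$, so \eqref{eq:large} holds. By Proposition \ref{prop:var} with modulus $1$, this happens for a proportion $O(A^{1/360-1/10+\epsilon})$ of forms.
\end{proof}

\end{document}
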